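\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{quest}{Question}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\bQp}{\bar{\mathbb{Q}}_p}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
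\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title{Regular Crystalline Lifts without Ramified Extension of Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group with smooth center for which $p$ is a good prime, for instance $\GL_n$ with $p$ arbitrary. We show that every $G(\bFp)$-valued Galois representation of a $p$-adic field $K$ has a Hodge--Tate regular crystalline lift with coefficients in an unramified extension of $K$. This removes the hypothesis of complete reducibility from a theorem of Lin. We also show that the statement fails for $\SL_2$ when $p=2$.
\end{abstract}

\section{Introduction}

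Throughout, $K$ is a finite extension of $\Qp$ with absolute Galois group $G_K$, and $G$ is a split connected reductive group over $\Zp$. All representations and cochains are continuous.

\subsection{}
A lift of a mod $p$ Galois representation is most useful when one controls both its $p$-adic Hodge theory and its ring of coefficients. The following theorem does both.

\begin{thm*}[Lin, {\cite[Theorem 2]{L20}}]
If $\bar\rho:G_K\to G(\bFp)$ has $G$-completely reducible image, then $\bar\rho$ lifts to $G(W(\bFp))$, and it has a Hodge--Tate regular crystalline lift to $G(\cO_{K^{\ur}})$.
\end{thm*}

\begin{quest}\label{quest}
Does this remain true without complete reducibility?
\end{quest}

Later results on general $\bar\rho$ control one of the two aspects at a time. Emerton and Gee \cite[Theorem 6.4.4]{EG23} construct regular crystalline lifts for $\GL_n$ after an unspecified finite extension of coefficients. Also allowing such an extension, Lin constructs crystalline or de Rham lifts for $G_2$ and for classical groups \cite{L20b,L23} and, under standing hypotheses, for $F_4$ and for $[K:\Qp]>\frac12\dim G$ \cite[Theorem 16.5]{L26}. Pa\v sk\=unas and Quast \cite{PQ24} obtain lifts to characteristic $0$ for all $G$, with no Hodge-theoretic condition.

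As for the coefficients, B\"ockle \cite{Bo03} lifts $\GL_n(k)$-valued representations to $W_2(k)$ (see also \cite{CDF24}), and Luo \cite{Lu26} has recently lifted them to $W(k)$. These statements do not provide crystalline lifts.

\subsection{}
We work under the following hypothesis.
\begin{itemize}
\item[(H)] The prime $p$ is good for $G$, and the center of $G$ is smooth over $\Zp$.
\end{itemize}
It holds for $\GL_n$ and $\PGL_n$ for all $p$, for symplectic and special orthogonal groups if $p>2$, for $G_2,F_4,E_6,E_7$ if $p>3$, and for $E_8$ if $p>5$. Write $e_K$ for the ramification index of $K/\Qp$.

\begin{thm}[\ref{thm:triangular}, \ref{thm:unobstructed}, \ref{thm:approx}]\label{thm:main}
Assume \textup{(H)}. Let $\bar\rho:G_K\to G(\bFp)$ be any representation, and let $E/\Qp$ be a finite extension.
\begin{itemize}
\item If the prime-to-$p$ part of $e_K$ divides $e_E$, then $\bar\rho$ has a Hodge--Tate regular crystalline lift $G_K\to G(\cO_{E'})$ for some finite unramified extension $E'/E$.
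\item For arbitrary $E$, there is a Hodge--Tate regular lift over such an $\cO_{E'}$ which becomes crystalline over a finite tamely ramified extension of $K$.
\end{itemize}
\end{thm}

Taking $E=K$ in the first part and $E=\Qp$ in the second answers Question \ref{quest} affirmatively under (H). If $K/\Qp$ is unramified, or more generally if $e_K$ is a power of $p$, we obtain regular crystalline lifts over $W(\bFp)$ itself. To our knowledge this is new even for $G=\GL_n$ and $K=\Qp$.

Section \ref{sec:examples} shows that the theorem is sharp in three respects. The divisibility is the weakest possible condition on $e_K$ and $e_E$. The extension $E'/E$ can be necessary even when $\bar\rho$ is defined over the residue field of $E$. Finally, (H) cannot simply be dropped, because Question \ref{quest} has a negative answer for $\SL_2$ over every unramified extension of $\bQ_2$. We do not determine which other pairs $(G,p)$ violating (H) satisfy the conclusion.

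\subsection{}
The proof passes through \emph{triangular} representations (Definition \ref{dfn:triangular}). These take values in a parabolic subgroup, and their Levi part is a tame representation twisted by unramified characters and by $p$-adic powers of the cyclotomic character. We first construct a triangular lift over the Witt vectors. We then move it $p$-adically, over the same field, to a point where the obstructions vanish. From there we can move it to a regular crystalline point. Only the first step uses (H).

The first two steps rest on one idea, borrowed from Kempf's theory of instability \cite{Ke78}. Among all filtrations adapted to the representation we choose one of minimal norm. By Tate duality an obstruction gives a nilpotent element of the Lie algebra, and the cocharacter associated with this element produces a filtration of smaller norm. The description of the tame part and its Lubin--Tate lifts are taken from \cite{L20}. Widely spaced weights are used to make extensions crystalline, as in \cite{EG23}.

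\subsection*{Conventions}
We put $\Gamma=G_K$. Let $I$ be its inertia group and $F\in\Gamma$ a lift of Frobenius. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. We write $\epsilon=\omega\chi$, where $\omega$ has order prime to $p$ and $\chi$ takes values in $1+p\Zp$. We use local Tate duality freely; in particular $H^2(\Gamma,V)=V(-1)_\Gamma$. A $G$-valued representation is crystalline if its composite with a faithful representation of $G$ is crystalline. It is Hodge--Tate regular if none of its labeled Hodge--Tate cocharacters is killed by a root.

\section{Cocharacters and nilpotent elements}

\subsection{Gradings}\label{ss:gradings}
Fix a split maximal torus $T\subset G$ with root system $\Phi$, and let $\fg$ be the Lie algebra of $G$. Hypothesis (H) says that $X^*(T)/\bZ\Psi$ has no $p$-torsion for any subset $\Psi\subset\Phi$.

A rational cocharacter $\lambda$ defines a parabolic subgroup $P(\lambda)$ and subspaces $\fg_{\lambda=r}$, $\fg_{\lambda\ge r}$, and so on. For the cocharacter named $\lambda$ we shorten these to $\fg_r$ and $\fg_{\ge r}$. For $r>0$ let $U_{\ge r}$ be the normal subgroup of $P(\lambda)$ generated by the root groups of degree at least $r$. Chevalley's commutator formula gives a $P(\lambda)$-equivariant isomorphism
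\[
U_{\ge r}/U_{\ge 2r}\cong\fg_{\ge r}/\fg_{\ge 2r},\qquad u\mapsto\bar u,
\]
and $u\in U_{\ge r}$ acts on $\fg_{\ge m}/\fg_{\ge m+2r}$ as $1+\ad\bar u$. We call the component of $\bar u$ in $\fg_r$ the \emph{leading term} of $u$.

For commuting rational cocharacters put $(\lambda,\mu)=\sum_\alpha\langle\lambda,\alpha\rangle\langle\mu,\alpha\rangle$, summed over the roots of a maximal torus containing both. The \emph{norm} of $\lambda$ is $(\lambda,\lambda)$.

\begin{lem}\label{lem:optimal}
Let $A\subset T$ be a subtorus. For each rational $\eta\in(0,1)$ let $C_\eta$ be a subset of $X_*(A)_\bQ$, and suppose that these sets have a common element. Suppose also that $\lambda'\in C_\eta$ whenever $\lambda\in C_\eta$ and $\fg_{\lambda\ge r}\subset\fg_{\lambda'\ge r}$ for $r=\eta,1,2-\eta$.

Then there exist $\eta$, an element $\lambda\in C_\eta$ of minimal norm, and $\mu\in X_*(A)_\bQ$ such that for all $\alpha\in\Phi$
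\begin{equation}\label{eq:mu}
2-\eta\le\langle\lambda,\alpha\rangle<2\ \Rightarrow\ \langle\mu,\alpha\rangle=1,
\qquad
\langle\lambda,\alpha\rangle\ge1\ \Rightarrow\ \langle\mu,\alpha\rangle>0.
\end{equation}
\end{lem}

\begin{proof}
Each $C_\eta$ is a finite union of closed rational polyhedra, so it contains a point $\lambda_\eta$ of minimal norm. The common element bounds these norms. Hence, along some sequence $\eta\to0$, the numbers $\langle\lambda_\eta,\alpha\rangle$ converge to $2\langle\mu,\alpha\rangle$ for some $\mu\in X_*(A)_{\mathbb R}$. For $\eta$ far enough along the sequence, $\lambda_\eta$ and $\mu$ satisfy \eqref{eq:mu}. These are rational linear conditions on $\mu$, so they also have a rational solution.
\end{proof}

\subsection{Associated cocharacters}
In this subsection all groups are over $\bFp$. Call a group \emph{standard} if it is a product of general linear groups and of simply connected simple groups, not of type $A$, for which $p$ is good. A reductive group in good characteristic has the same adjoint group as a standard group. We use the following known facts.

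\begin{itemize}
\item[(F1)] \cite[2.9, 5.3, 5.8, 5.9]{Ja04} If $G$ is standard, then $\fg$ has a nondegenerate invariant bilinear form. Every nilpotent $e\in\fg$ has an \emph{associated} cocharacter $h$: one has $e\in\fg_{h=2}$, and $h$ takes values in the derived group of $Z_G(S)$ for some maximal torus $S$ of $Z_G(e)$. Moreover $Z_G(e)\subset P(h)$, and $\ad e$ is injective on $\fg_{h<0}$.
\item[(F2)] \cite[3.10, 3.12, 3.22]{BMR05} A subgroup which is irreducible in a Levi subgroup of $G$ is $G$-completely reducible. A closed normal subgroup of a $G$-completely reducible subgroup is $G$-completely reducible, and its centralizer is reductive.
\item[(F3)] \cite[Theorem 1.1]{He13} All centralizers of closed subgroup schemes in a connected reductive group are smooth if and only if $p$ is pretty good for the group. This condition holds for standard groups, and it implies (H).
\end{itemize}

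\begin{prop}\label{prop:nilp}
Let $G$ be standard. Let $\Delta\subset G$ be a closed subgroup and $\lambda$ a cocharacter commuting with $\Delta$, such that $\Delta\cdot\lambda(\Gm)$ is $G$-completely reducible. Let $j>0$, and let $e\in\fg_{-j}$ be a nonzero eigenvector for $\Delta$.

Then there are a cocharacter $h$ of the derived group of $G$, commuting with $\Delta$ and $\lambda$, and an element $e'\in\fg_{h=2}$ with $e-e'\in\fg_{h>2}$, such that:
\begin{itemize}
\item[(1)] $\ad e'$ is injective on $\fg_{h<0}$;
\item[(2)] $(\lambda,h)<0$;
\item[(3)] if $\Delta_1$ is a closed normal subgroup of $\Delta$ fixing $e$, then $\ad e':\fg^{\Delta_1}_{h=i}\to\fg^{\Delta_1}_{h=i+2}$ is surjective for $i\ge-1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $h_0$ be associated with $e$. The group $\Delta\cdot\lambda(\Gm)$ preserves the line through $e$, so it lies in $Z_G(e)h_0(\Gm)\subset P(h_0)$. By complete reducibility it centralizes $h=uh_0u^{-1}$ for some $u$ in the unipotent radical of $P(h_0)$. Put $e'=\Ad(u)e$. Then $h$ is associated with $e'$, which gives (1), and $e-e'\in\fg_{h>2}$. Thus $e'$ is the $h$-weight $2$ component of $e$, and $\Delta\cdot\lambda(\Gm)$ acts on $e$ and $e'$ by the same character.

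(2) The cocharacter $2\lambda+jh$ lies in $Z_G(e')\cap Z_G(h)$. The torus $S$ of (F1) is a maximal torus of this group, so we may assume that it contains $2\lambda+jh$. Since $h$ lies in the derived group of $Z_G(S)$, we get $(2\lambda+jh,h)=0$. Hence $(\lambda,h)<0$.

(3) By (F2) and (F3), $H=Z_G(\Delta_1)^\circ$ is reductive with Lie algebra $\fh=\fg^{\Delta_1}$. A centralizer in $H$ is open in a centralizer in $G$, hence smooth. So $H$ satisfies (H), by (F3) again.

Let $H'$ be the standard group with the same adjoint group as $H$, and let $\tilde H$ be its derived group. We have $h$-graded maps
\[
\fh\longleftarrow\tilde\fh\subset\fh',\qquad \fh'\longrightarrow\fh^{\ad}\twoheadleftarrow\fh,
\]
all bijective in nonzero weights. The last one is surjective because the center of $H$ is smooth. The first pair of maps and (1) show that $\ad e'$ is injective on $\fh'_{h<0}$. By self-duality of $\fh'$, it maps $\fh'_{h=i}$ onto $\fh'_{h=i+2}$ for $i\ge-1$. The second pair of maps transfers this to $\fh$.
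\end{proof}

\section{The structure of mod $p$ Galois representations}

Fix $\bar\rho:\Gamma\to G(\bFp)$. Since $G$ is smooth, we may conjugate $\bar\rho$ freely. We write $k$ for a finite subfield of $\bFp$ which is enlarged whenever convenient, and put $W=W(k)$ and $W_n=W/p^n$.

\subsection{The tame part}\label{ss:tame}
Choose a parabolic subgroup minimal among those containing $\bar\rho(\Gamma)$, and a Levi subgroup $L$ of it. The projection $\bar s:\Gamma\to L(\bFp)$ of $\bar\rho$ is $L$-irreducible. By \cite[Lemma 3, Theorem 4]{L20}, $\bar s$ is tame and $\bar s(I)$ lies in a unique maximal torus of $L$. We conjugate so that this torus is $T$. Then $L$ is defined over $\Zp$, the group $\bar s(\Gamma)$ normalizes $T$, and no root of $L$ is trivial on $\bar s(I)$.

Let $A$ be the maximal central torus of $L$, and let $w$ be the image of $\bar s(F)$ in the Weyl group. Irreducibility gives $X_*(T)^w=X_*(A)$.

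Define a lift $s_0:\Gamma\to N_L(T)(W)$ of $\bar s$ by taking the Teichm\"uller lift on $I$ and any lift of $\bar s(F)$.

\begin{dfn}\label{dfn:triangular}
Let $E$ be a finite extension of $W[1/p]$. A \emph{twist} of $s_0$ is a representation $s=s_0\cdot\nu(\chi)\cdot\theta$, where $\nu\in X_*(A)\otimes\Zp$ and $\theta:\Gamma\to A(\cO_E)$ is unramified.

A representation $\Gamma\to G(E)$ is \emph{triangular} if some $G(E)$-conjugate of it takes values in a parabolic subgroup $P=LU$ with Levi subgroup $L$, and its projection to $L$ (its \emph{Levi part}) is a twist of $s_0$.
\end{dfn}

If $s$ is $\bar s$ or a twist of $s_0$, then $Z_L(s(I))^\circ=T$, so the reduced neutral component of $Z_L(s)$ is $A$. As $L=Z_G(A)$, it follows that \emph{$A$ is a maximal torus of $Z_G(s)$}.

\begin{lem}\label{lem:kummer}
Assume \textup{(H)}. The lift $s_0$ can be chosen with the following property. Let $\Psi$ be a $w$-stable set of roots on which some $\mu\in X_*(A)_\bQ$ takes the constant value $1$, and put $\fg_\Psi=\bigoplus_{\alpha\in\Psi}\fg_\alpha$. Then there is a twist $s=s_0\nu(\chi)$ for which all the maps
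\[
Z^1(\Gamma,\fg_\Psi(W_{n+1}))\to Z^1(\Gamma,\fg_\Psi(W_n))
\]
are surjective.
\end{lem}

\begin{proof}
We choose $s_0(F)$ so that it permutes the root vectors of a Chevalley basis up to Teichm\"uller scalars. For odd $p$, take the product of a Teichm\"uller point of $T$ and an element of $N_G(T)(\bZ)$. For $p=2$, (H) forces $G^{\ad}$ to be a product of groups $\PGL_n$. We take monomial matrices with Teichm\"uller entries there, and lift along the smooth map $G\to G^{\ad}$.

The functional $\mu$ is integral on the lattice spanned by $\Psi$ and the roots of $L$. By (H), its restriction to this lattice extends to a homomorphism $\nu:X^*(T)\to\Zp$. Then $\nu\in X_*(A)\otimes\Zp$, and $\Gamma$ acts on $\fg_\Psi(W)(-1)$ through $\Ad s_0\otimes\omega^{-1}$. This module is a sum of modules induced from characters of order prime to $p$. Therefore its module of coinvariants, which is $H^2(\Gamma,\fg_\Psi(W))$, is free over $W$. Hence $p^n:H^2(\Gamma,\fg_\Psi(k))\to H^2(\Gamma,\fg_\Psi(W_{n+1}))$ is injective, and the claim follows.
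\end{proof}

The next lemma translates Proposition \ref{prop:nilp} into Galois cohomology. Coefficients are in $\bFp$, and $\Gamma$ acts through $\bar s$.

\begin{lem}\label{lem:destab}
Assume that $p$ is good. Let $\lambda\in X_*(A)_\bQ$ and $j>0$, and let $\phi:\fg_j\to\bFp(1)$ be a nonzero $\Gamma$-equivariant linear map. For $0<r<j$ define $\phi_r:\fg_r\to\fg_{j-r}^*(1)$ by $X\mapsto\phi([X,-])$.

Then there is a cocharacter $h$ commuting with $\bar s$ and $\lambda$ such that $(\lambda,h)<0$ and, for all such $r$,
\[
\ker\phi_r\subset\fg_r\cap\fg_{h\ge0},\qquad \ker H^1(\Gamma,\phi_r)\subset H^1(\Gamma,\fg_r\cap\fg_{h\ge0}).
\]
\end{lem}

\begin{proof}
We look for $h$ in the simply connected cover of the derived group. The problem then depends only on the adjoint group, so we work in the corresponding standard group. Let $\Delta$ and $\Delta_1$ be the preimages in it of the adjoint images of $\bar s(\Gamma)$ and $\bar s(\ker\omega)$.

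The invariant form identifies $\phi$ with an element $e\in\fg_{-j}$ on which $\Gamma$ acts by $\omega^{-1}$. It identifies $\phi_r$ with the restriction of $\ad e:\fg\to\fg(1)$ to $\fg_r$. By (F2), Proposition \ref{prop:nilp} applies to a multiple of $\lambda$, and gives $h$ and $e'$. The first inclusion follows by looking at the lowest $h$-weight component of an element of the kernel. The second follows in the same way, once we show that for $i<0$ the injection
\[
\ad e':M=\fg_{h=i}\longrightarrow M'=\fg_{h=i+2}(1)
\]
is injective on $H^1(\Gamma,-)$.

A class in the kernel comes from $H^0(\Gamma,M'/M)$, so it is inflated from the tame quotient of $\Gamma$. It is therefore unramified. The unramified classes form the space $M^I/(F-1)=M_\Gamma$. The map $M_\Gamma\to M'_\Gamma$ is dual to
\[
\ad e':\fg_{h=-i-2}(-1)^\Gamma\to\fg_{h=-i}^\Gamma .
\]
This is surjective by Proposition \ref{prop:nilp}(3), because $\ker\omega$ has index prime to $p$.
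\end{proof}

\subsection{Two quotients of the Galois group}
In this subsection $p$ is odd. Let $\Qp(p)$ be the maximal pro-$p$ extension of $\Qp$. Its Galois group is a free pro-$p$ group by a theorem of Shafarevich \cite[II.5.6]{Se97}. Let $K^t$ be the maximal tame extension of $K$, and put
\[
Q_1=\Gal(K^t\Qp(p)/K)=\Gamma/N_1.
\]
The kernel of $Q_1\to\Gal(\Qp(p)/\Qp)$ embeds in $\Gal(K^t/K)$ and fixes the unramified $\Zp$-extension, so its order is prime to $p$. Hence $\operatorname{cd}_pQ_1\le1$. In particular, cocycles of $Q_1$ lift along equivariant surjections of finite $p$-groups \cite[I.3.4]{Se97}. Note that $\epsilon$ and all twists of $s_0$ factor through $Q_1$.

Below, a \emph{module} is a finite $\Zp[Q_1]$-module. If $V$ is a module, so is $V^D=\Hom(V,\mu_{p^\infty})$.

\begin{lem}\label{lem:Q}
There is a closed normal subgroup $N_2$ of $\Gamma$, contained in $N_1$, such that $Q_2=\Gamma/N_2$ has the following properties.
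\begin{itemize}
\item[(1)] For every module $V$, the groups $H^1(Q_2,V)$ and $H^1(Q_1,V^D)$ are exact annihilators under Tate duality.
\item[(2)] The functor $Z^1(Q_2,-)$ preserves surjections of modules.
\item[(3)] For every pairing of modules $V\otimes M\to M'$, the cup product $H^1(Q_2,V)\otimes H^1(Q_1,M)\to H^2(Q_2,M')$ is zero.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal H(V)\subset H^1(\Gamma,V)$ be the annihilator of $H^1(Q_1,V^D)$. It is functorial in $V$. Since $H^2(Q_1,-)=0$, we have three facts.
\begin{itemize}
\item $\mathcal H(V)$ contains $H^1(Q_1,V)$.
\item Restriction identifies $H^1(\Gamma,V)/H^1(Q_1,V)$ with $\Hom_\Gamma(N_1,V)$.
\item If $V\subset V'$, then $\mathcal H(V)$ is the preimage of $\mathcal H(V')$, because $H^1(Q_1,V'^D)\to H^1(Q_1,V^D)$ is surjective.
\end{itemize}

(1) Let $N_2$ be the intersection of the kernels of the homomorphisms $c|_{N_1}$, for all $V$ and all $c\in\mathcal H(V)$. Then $\mathcal H(V)\subset H^1(Q_2,V)$. Conversely, let $c\in H^1(Q_2,V)$. By compactness, the kernel of $c|_{N_1}$ contains that of $c'|_{N_1}$ for some $V'$ and some $c'\in\mathcal H(V')$. The three facts allow us to replace $V'$ by $c'(N_1)$ without changing $c'|_{N_1}$. Then $c|_{N_1}=f\circ c'|_{N_1}$ for a map of modules $f:V'\to V$. So $c\in f_*c'+H^1(Q_1,V)\subset\mathcal H(V)$.

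(2) Let $0\to V'\to V\to V''\to0$ be exact, and let $c\in\mathcal H(V'')$. The boundary map $H^0(\Gamma,V'^D)\to H^1(\Gamma,V''^D)$ lands in $H^1(Q_1,V''^D)$. By duality $c$ has trivial boundary in $H^2(\Gamma,V')$, so it lifts to $\tilde c\in H^1(\Gamma,V)$. The functional defined by $\tilde c$ on $H^1(Q_1,V^D)$ factors through $H^1(Q_1,V'^D)$. It is therefore given by a class $c'\in H^1(\Gamma,V')$, and $\tilde c-c'\in\mathcal H(V)$ lifts $c$. Coboundaries also lift.

(3) A class in $H^1(Q_1,M)$ defines an extension of modules of $V$ by $M'$. Up to sign, the cup product is its boundary map, which vanishes by (2).
\end{proof}

\section{Triangular lifts over the Witt vectors}

\begin{thm}\label{thm:triangular}
Assume \textup{(H)}. For suitable $k$, $L$ and $s_0$, the representation $\bar\rho$ has a triangular lift $\Gamma\to G(W)$.
\end{thm}

For $\GL_n$, the existence of some lift over $W$ is Luo's theorem \cite{Lu26}. The later sections also need the shape of the Levi part. We take $s_0$ as in Lemma \ref{lem:kummer}, and assume that $p$ is odd until subsection \ref{ss:two}.

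\subsection{Adapted representations}
Let $\eta\in(0,1)$ be rational and let $\lambda\in X_*(A)_\bQ$. Put $\cP=L\ltimes U_{\ge\eta}$. We say that a conjugate $\rho$ of $\bar\rho$ is \emph{adapted} to $\lambda$ if it takes values in $\cP$, has Levi part $\bar s$, and satisfies
\begin{equation}\label{eq:adapted}
\rho(N_1)\subset U_{\ge1},\qquad \rho(N_2)\subset U_{\ge2-\eta}.
\end{equation}
Let $C_\eta$ be the set of $\lambda$ to which some $G(\bFp)$-conjugate of $\bar\rho$ is adapted. A large multiple of a cocharacter defining the parabolic of \ref{ss:tame} lies in every $C_\eta$. So Lemma \ref{lem:optimal} applies, and we fix $\eta,\lambda,\mu$ as given there. We replace $\bar\rho$ by a conjugate adapted to $\lambda$, which we may assume is defined over $k$.

Put
\[
V=U_{\ge1}/U_{\ge2}=\fg_{\ge1}/\fg_{\ge2},\qquad V'=\fg_{\ge2-\eta}/\fg_{\ge2}\subset V.
\]
The group $U_{\ge\eta}$ acts trivially on $V'$. By \eqref{eq:mu}, Lemma \ref{lem:kummer} applies to the set of roots in $V'$; let $s$ be the resulting twist. A representation of $\Gamma$ in $\cP(W_n)$ or in $(\cP/U_{\ge2})(W_n)$ is called \emph{adapted} if it has Levi part $s$ and satisfies \eqref{eq:adapted}. This condition can be checked modulo $U_{\ge2}$.

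\begin{lem}\label{lem:low}
Let $\rho:\Gamma\to\cP(W_n)$ be adapted.

(1) There are a representation $\rho':Q_1\to\cP(W_n)$ with Levi part $s$, and cocycles $c\in Z^1(Q_2,V(W_n))$ and $c'\in Z^1(\Gamma,V'(W_n))$ for the action through $\rho'$, such that $\rho\equiv(c+c')\rho'$ modulo $U_{\ge2}$.

(2) The representation $\rho\bmod U_{\ge2}$ has an adapted lift to $(\cP/U_{\ge2})(W_{n+1})$.
\end{lem}

\begin{proof}
(1) Modulo $U_{\ge1}$, $\rho$ factors through $Q_1$, so it lifts to some $\rho'$. Modulo $U_{\ge2}$, the quotient $\rho\rho'^{-1}$ is a cocycle with values in $V$, whose image in $V/V'$ factors through $Q_2$. Lift this image to $c$ by Lemma \ref{lem:Q}(2), and let $c'$ be the difference.

(2) Lift $\rho'$, with Levi part $s$, using $\operatorname{cd}_pQ_1\le1$. Then lift $c$ by Lemma \ref{lem:Q}(2), and $c'$ by Lemma \ref{lem:kummer}.
\end{proof}

\subsection{Removing the obstruction}
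Here Lie algebras are over $k$. Unless stated otherwise, $\Gamma$ acts on $\fg_{\ge r}$ through $\bar\rho$, and on $\fg_r=\fg_{\ge r}/\fg_{>r}$ through $\bar s$. Put
\[
\mathcal L=\{z\in Z^1(\Gamma,\fg_{\ge\eta}/\fg_{\ge2}) : z(N_1)\subset V,\ z(N_2)\subset V'\}.
\]

\begin{prop}\label{prop:onto}
The boundary map $\partial:\mathcal L\to H^2(\Gamma,\fg_{\ge2})$ is surjective.
\end{prop}

\begin{proof}
Suppose not. By duality there is a nonzero equivariant map $\phi:\fg_{\ge2}\to k(1)$ which kills $\partial\mathcal L$. Let $j\ge2$ be maximal with $\phi(\fg_{\ge j})\ne0$. Then $\phi$ induces a nonzero equivariant map on $\fg_j$, and we have the maps $\phi_r$ of Lemma \ref{lem:destab}. The choice of $\phi$ implies:
\begin{itemize}
\item[($\dagger$)] If $z:\Gamma\to\fg_{\ge\eta}$ is a cochain with $z(N_1)\subset\fg_{\ge1}$ and $z(N_2)\subset\fg_{\ge2-\eta}$, and if $dz$ has values in $\fg_{\ge j}$, then $\phi(dz)=0$ in $H^2(\Gamma,k(1))$.
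\end{itemize}
Let
\[
a\in Z^1(\Gamma,\fg_\eta),\qquad y:N_1\to\fg_1,\qquad b:N_2\to\fg_{2-\eta}
\]
be the leading terms of $\bar\rho\bar s^{-1}$, of $\bar\rho|_{N_1}$ and of $\bar\rho|_{N_2}$.

\emph{Step 1: $\phi_\eta(a)$ is a coboundary.} Let $v\in Z^1(\Gamma,\fg_{j-\eta})$, and view it as a cochain $z$ with values in $\fg_{\ge j-\eta}$. Then $dz\equiv[a\cup v]$ modulo $\fg_{>j}$. By ($\dagger$), $\phi_\eta(a)\cup v=0$. This holds for all $v$, so duality gives the claim.

\emph{Step 2: $\phi_1(y)=0$.} The group $N_1$ acts trivially on $M=\fg_{\ge j-1}/\fg_{\ge j}$. Pushing out $\fg_{\ge j-1}$ along $\phi:\fg_{\ge j}\to k(1)$ gives an extension of $M$ by $k(1)$. By ($\dagger$), its class in $H^1(\Gamma,M^*(1))$ annihilates $H^1(Q_2,M)$. By Lemma \ref{lem:Q}(1), $N_1$ acts trivially on the extension. This says that $\phi([y(g),X])=0$ for all $g\in N_1$ and $X\in\fg_{j-1}$.

\emph{Step 3: $\phi_{2-\eta}(b)=0$.} Write $\bar\rho\equiv(c+c')\rho'$ as in Lemma \ref{lem:low}. Let $\beta\in Z^1(\Gamma,\fg_{2-\eta})$ be the leading term of $c'$, so that $\beta|_{N_2}=b$. Put $m=j-2+\eta\ge\eta$ and
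\[
M=\fg_{\ge m}/\fg_{\ge m+2},\qquad M'=\fg_{\ge m+1}/\fg_{\ge m+2}.
\]
Then $\bar\rho$ acts on $M$ as $(1+\ad(c+c'))\rho'$, and on $M'$ as $\rho'$.

Let $v\in Z^1(Q_1,\fg_m)$, and lift it to a cocycle $z_0:Q_1\to M$ for the action through $\rho'$. For the action through $\bar\rho$ we then have $dz_0=[(c+c')\cup z_0]$. By Lemma \ref{lem:Q}(3), there is a cochain $z_1:Q_2\to M'$ with $dz_1=-[c\cup z_0]$. The cochain $z=z_0+z_1$ maps $N_1$ into $M'$ and vanishes on $N_2$, and $dz=[c'\cup z_0]$. This has values in degrees $\ge j$, and its degree $j$ part is $[\beta\cup v]$. Since $m+2>j$, applying ($\dagger$) to a lift of $z$ gives $\phi_{2-\eta}(\beta)\cup v=0$. By Lemma \ref{lem:Q}(1), $\phi_{2-\eta}(\beta)$ vanishes on $N_2$.

\emph{Step 4.} Let $h$ be given by Lemma \ref{lem:destab}. By Steps 1--3, $y$ and $b$ take values in $\fg_{h\ge0}$, and so does $a$ up to a coboundary. Conjugating $\bar\rho$ by an element of $U_{\ge\eta}(\bFp)$ removes this coboundary. It preserves adaptedness and does not change $y$ or $b$. Since $A$ is a maximal torus of $Z_G(\bar s)\cap Z_G(\lambda)$, a further conjugation by an element of this group arranges that $h\in X_*(A)$.

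Now $\bar\rho$ is adapted to $\lambda+th$ for small rational $t>0$. Indeed, in each of the three conditions, the roots occurring in the leading term pair nonnegatively with $h$, and all other roots that occur have degree strictly above the required bound. But $(\lambda,h)<0$, so $\lambda+th$ has smaller norm than $\lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triangular} for odd $p$]
Let $\rho_n:\Gamma\to\cP(W_n)$ be an adapted lift of $\bar\rho$, and let $\tau$ be an adapted lift of $\rho_n\bmod U_{\ge2}$ to $W_{n+1}$ (Lemma \ref{lem:low}). The obstruction to finding a representation in $\cP(W_{n+1})$ which lifts both $\rho_n$ and $\tau$ lies in $H^2(\Gamma,\fg_{\ge2})$. For $z\in\mathcal L$, the representation $(1+p^nz)\tau$ is another adapted lift, and using it changes the obstruction by $\partial z$. By Proposition \ref{prop:onto} we can make the obstruction vanish. The resulting $\rho_{n+1}$ is adapted. The limit $\Gamma\to\cP(W)$ is triangular, since $\cP$ lies in a parabolic with Levi subgroup $L$.
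\end{proof}

\subsection{The case $p=2$}\label{ss:two}
Here $G^{\ad}$ is a product of groups $\PGL_n$. Since $H^2(\Gamma,\bFp^\times)=0$ by a theorem of Tate, each factor of $\bar\rho^{\ad}$ comes from a linear representation $D$. Let $D_1,D_2,\dots$ be the layers of the socle filtration of $D$, starting with the socle. Split the filtration linearly, and decompose each layer into irreducible representations. We take $L$ in \ref{ss:tame} to be the stabilizer of these decompositions. There is $\lambda\in X_*(A)_\bQ$ which acts on $\Hom(D_{i+r},D_i)$ with weight $r$, and $\bar\rho\equiv\bar s$ modulo $U_{\ge1}$.

We repeat the preceding proof with $\eta=1$ and $\mu=\lambda$, omitting the conditions on $N_1$ and $N_2$. Thus $V=V'=\fg_1$ and $\mathcal L=Z^1(\Gamma,\fg_1)$. Lemma \ref{lem:low}(2) now follows directly from Lemma \ref{lem:kummer}, so only Proposition \ref{prop:onto} needs a new argument.

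If it fails, Step 1 still applies. For some factor $D$ and some $j\ge2$, it gives equivariant maps $e_i:D_i\to D_{i+j}(1)$, not all zero, such that
\[
a_{i+j-1}\circ e_i=e_{i-1}\circ a_{i-1}\quad\text{in }\Ext^1_\Gamma(D_i,D_{i+j-1}(1)).
\]
Here $a_i\in\Ext^1_\Gamma(D_{i+1},D_i)$ are the classes defined by $D$, and $e_0=0$. Take $i$ minimal with $e_i\neq0$. The right side vanishes, so $e_i$ lifts to the extension of $D_{i+j}(1)$ by $D_{i+j-1}(1)$. As $D_i$ is semisimple, the lift lands in the socle of this extension, which is $D_{i+j-1}(1)$. Hence $e_i=0$, a contradiction. This completes the proof of Theorem \ref{thm:triangular}. \qed

\section{Deformations of triangular representations}

Hypothesis (H) is not used in this section. Fix a finite extension $E$ of $W[1/p]$; Lie algebras are now over $E$.

For a linear algebraic group $H$ over $E$, give $\Hom(\Gamma,H(E))$ the topology of convergence on a finite set of topological generators of $\Gamma$. Near any point $\rho$, it is the set of $E$-points of a rigid analytic space $X_H$ whose completed local ring at $\rho$ pro-represents the framed deformations of $\rho$. For $\GL_n$ this is \cite[2.3.3, 2.3.5]{Ki09}, and in general $X_H$ is a closed subspace of $X_{\GL_n}$.

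\begin{thm}\label{thm:unobstructed}
Every neighborhood of a triangular representation $\Gamma\to G(E)$ contains a triangular representation $\rho:\Gamma\to G(E)$ such that $\epsilon$ is not a Jordan--H\"older factor of $\Ad\rho$.
\end{thm}

\subsection{A quadratic model}
Fix a twist $s$ of $s_0$, and let $\Gamma$ act on $\fg$ through $s$. Let $S$ be the Zariski closure of $(s,\epsilon)(\Gamma)$ in $G\times\Gm$. Its neutral component is a torus, so its representations are semisimple. For a representation $V$ of $S$, write $V^{(n)}$ for the $\epsilon^n$-eigenspace. Then $H^2(\Gamma,V)=V^{(1)}$.

Put $Z=Z_G(s)$, a reductive group with Lie algebra $\fz=\fg^{(0)}$, and let $\fa$ be the Lie algebra of $A$. The cup product and the Lie bracket give a symmetric pairing $[\ ,\ ]$ on $H^1(\Gamma,\fg)$ with values in $\fg^{(1)}$.

The following lemma is an analogue of the quadraticity theorem of Goldman and Millson \cite{GM88}. Its proof uses relative completion, for which see \cite{HM03}.

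\begin{lem}\label{lem:model}
Let $P=LU$ range over the parabolics with Levi subgroup $L$, and let $\fu$ be the Lie algebra of $U$. To each $x\in H^1(\Gamma,\fu)$ with $[x,x]=0$ one can attach a representation $\rho_x:\Gamma\to P(E)$ with Levi part $s$, depending continuously on $x$, so that the following hold.
\begin{itemize}
\item[(1)] Every representation in $P(E)$ with Levi part $s$ is conjugate to some $\rho_x$.
\item[(2)] If $x$ and $x'$, possibly for different $P$, are conjugate under $Z(E)$, then so are $\rho_x$ and $\rho_{x'}$.
\item[(3)] Let $\xi\in\Hom(\Gamma,\fa)$. Suppose there is $x_t\in H^1(\Gamma,\fu)[[t]]$ with $x_0=x$ and $[t\xi+x_t,t\xi+x_t]=0$. Then for small $t\in E$ there are representations in $P(E)$ with Levi part $s\exp(t\xi)$, and they tend to $\rho_x$ as $t\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the finite-dimensional $E$-representations of $\Gamma$ whose Jordan--H\"older factors are representations of $S$. Their Tannakian group has the form $\mathcal G=\mathcal N\rtimes S$, with $\mathcal N$ pro-unipotent. Let $\fn$ be the Lie algebra of $\mathcal N$. The category is closed under extensions. Hence the map from $H^i(\mathcal G,-)$ to $H^i(\Gamma,-)$ is bijective for $i\le1$ and, by dimension shifting, injective for $i=2$. For a representation $V$ of $S$ we have $H^i(\mathcal G,V)=\Hom_S(H_i(\fn),V)$.

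Thus $\mathsf H=H_1(\fn)$ satisfies $\Hom_S(\mathsf H,V)=H^1(\Gamma,V)$. Also $H_2(\fn)\cong E(1)$, because $H^2(\Gamma,E(1))$ is spanned by cup products. So $\fn$ is $S$-equivariantly the quotient of the free pro-nilpotent Lie algebra $\ff=\prod_{n\ge1}\ff_n$ on $\mathsf H$ by a single relation $R=R_2+R_3+\cdots\in\ff^{(1)}$. Its quadratic part $R_2$ is dual to the cup product.

We claim that we can take $R=R_2$. By Tate duality, the map
\[
\Hom_S(\mathsf H,V)\to(\mathsf H\mathbin{\hat\otimes}V)^{(1)},\qquad d\mapsto(1\otimes d)R_2,
\]
is bijective for finite-dimensional $V$, and hence for inverse limits of such. The bracket $\mathsf H\mathbin{\hat\otimes}\ff_{n-1}\to\ff_n$ is surjective. So every element of $\ff_n^{(1)}$ equals $d(R_2)$ for an equivariant derivation $d$ sending $\mathsf H$ to $\ff_{n-1}$. If $R_n=d(R_2)$ with $n\ge3$, the automorphism given on $\mathsf H$ by $1-d$ removes $R_n$ and does not affect lower terms. Doing this for $n=3,4,\dots$ proves the claim.

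Therefore, for a nilpotent Lie algebra $\mathfrak v$ with an action of $S$, the equivariant homomorphisms $\fn\to\mathfrak v$ correspond to the $x\in H^1(\Gamma,\mathfrak v)$ with $[x,x]=0$. For $\mathfrak v=\fu$, define $\rho_x$ as the composite of $\Gamma\to\mathcal G(E)$ with $\mathcal N\rtimes S\to U\rtimes S\to P$. Each $\rho_x(g)$ is polynomial in $x$, and (2) is clear. Part (1) holds because all splittings of $U\rtimes S\to S$ are conjugate under $U(E)$.

For (3), take $\mathfrak v=(t\fa[t]\oplus\fu[t])\bmod t^n$ for every $n$. This gives a deformation of $\rho_x$ over $E[[t]]$ with Levi part $s\exp(t\xi)$. It is a formal solution of a system of analytic equations: those defining $X_P$, and those prescribing the Levi part on the generators of $\Gamma$. By Artin's approximation theorem \cite[Theorem 1.2]{Ar68}, the system has a convergent solution with the same constant term.
\end{proof}

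We need two facts about the grading by powers of $\epsilon$. Let $S_1$ be the kernel of $\epsilon:S\to\Gm$. The Lie algebra of the reductive group $Z_G(S_1)^\circ$ is $\bigoplus_n\fg^{(n)}$. The group $S/S_1=\Gm$ acts on $Z_G(S_1)^\circ$ through a rational cocharacter $\delta$ of its derived group. This cocharacter commutes with $S$ and with $A$. Hence
\[
\delta\in X_*(A)_\bQ,\quad\text{and $\delta$ acts on $\fg^{(n)}$ with weight $n$.}
\]
Secondly, by Vinberg's theorem on graded Lie algebras \cite[\S2]{Vi76}, $Z$ has finitely many geometric orbits on $\fg^{(1)}$, so it has an open orbit. If $\bar\fz$ denotes the image of $\fz$ in $\operatorname{End}(\fg^{(1)})$, then
\begin{equation}\label{eq:vinberg}
\dim\fg^{(1)}\le\dim\bar\fz .
\end{equation}

\subsection{Proof of Theorem \ref{thm:unobstructed}}
Let $\Omega$ be the union of the $G(E)$-conjugates of the given neighborhood, which we may assume open. Call a triangular $\rho\in\Omega$ \emph{minimal} if the multiplicity of $\epsilon$ in $\Ad\rho$ is as small as possible. Fix the Levi part $s$ of a minimal representation. The multiplicity is $\dim\fg^{(1)}$, and we must show that it is zero. Every $\rho_x$ which lies in $\Omega$ is minimal, and there is at least one.

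Let $\ur:\Gamma\to\Zp$ be the unramified homomorphism with $\ur(F)=1$. The classes $\ur$ and $\log\epsilon$ in $H^1(\Gamma,E)$ are linearly independent.

\paragraph{Claim 1.} \emph{Let $\rho_x\in\Omega$, and let $\xi=\ur\otimes\sigma_0+\log\epsilon\otimes\sigma_1$ with $\sigma_0\in\fa$ and $\sigma_1\in X_*(A)_\bQ$. If $\xi$ satisfies the hypothesis of Lemma \ref{lem:model}(3), then $\sigma_0$ and $\sigma_1$ kill $\fg^{(1)}$.}

\begin{proof}
For small $t\in\Qp$, the representation $s\exp(t\xi)$ is a twist of $s_0$, and it is the Levi part of a triangular element of $\Omega$. On the weight space in $\fg$ of a character $\beta$ of $A$, it acts as $\Ad s\otimes\exp(t\beta(\xi))$. If $\beta(\xi)\ne0$, this does not contain $\epsilon$ for small $t\neq0$. So the new multiplicity of $\epsilon$ is the dimension of the subspace of $\fg^{(1)}$ killed by $\xi$. The claim follows by minimality.
\end{proof}

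For $x\in H^1(\Gamma,\fg)$, take its component in $H^1(\Gamma,E)\otimes\fz$, and let $\bar x$ be the image of that component in $H^1(\Gamma,E)\otimes\bar\fz$.

\paragraph{Claim 2.} \emph{If $\rho_x\in\Omega$, then $\bar x=0$.}

\begin{proof}
It suffices to show that $\bar x\in\psi\otimes\bar\fz$ for each $\psi\in\{\ur,\log\epsilon\}$. This assertion is invariant under conjugating $x$ by $Z(E)$.

Choose $\psi'\in H^1(\Gamma,E(1))$ with $\psi\cup\psi'=1$. For a representation $V$ of $S$ there is a functorial decomposition
\[
H^1(\Gamma,V)=(\psi\otimes V^{(0)})\oplus H'(V)\oplus(\psi'\otimes V^{(1)}),
\]
where $H'(V)$ consists of the classes whose cup products with $\psi$ and $\psi'$ vanish. The functor $H'$ is exact, and $H'(V)$ is dual to $H'(V^*(1))$. Write $x=\psi\otimes a+y+\psi'\otimes b$. Then
\[
\tfrac12[x,x]=[a,b]+\tfrac12[y,y].
\]

Let $C_\eta$ be the set of $\lambda\in X_*(A)_\bQ$ for which some $Z(E)$-conjugate of $(a,y,b)$ lies in
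\[
Y=\fg^{(0)}_{\ge\eta}\oplus H'(\fg_{\ge1})\oplus\fg^{(1)}_{\ge2-\eta}.
\]
Since $x\in H^1(\Gamma,\fu)$, Lemma \ref{lem:optimal} applies; take $\eta,\lambda,\mu$ from it. Conjugate $x$ into $Y$, and change $P$ so that $\fu\supset\fg_{>0}$. We show that the differential
\begin{equation}\label{eq:diff}
Y\to\fg^{(1)}_{\ge2},\qquad(\dot a,\dot y,\dot b)\mapsto[\dot a,b]+[y,\dot y]+[a,\dot b]
\end{equation}
is surjective.

If it is not, the associated graded map
\[
\fg^{(0)}_{j-2+\eta}\oplus H'(\fg_{j-1})\oplus\fg^{(1)}_{j-\eta}\to\fg^{(1)}_j
\]
fails to be surjective for some $j\ge2$. Take a nonzero $e\in\fg^{(-1)}_{-j}$ orthogonal to its image under the Killing form. By duality, $\ad e$ kills the components $a_\eta$, $y_1$ and $b_{2-\eta}$. The graded Jacobson--Morozov theorem puts $e$ in an $\mathfrak{sl}_2$-triple over $E$ whose semisimple element comes from a cocharacter $h$ of $Z\cap Z_G(\lambda)$. This group has $A$ as a split maximal torus. After conjugating by one of its $E$-points, we may assume $h\in X_*(A)$.

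Since $\ad e$ is injective on $\fg_{h<0}$, the three components have nonnegative $h$-weights. Thus $\lambda+th\in C_\eta$ for small rational $t>0$. The cocharacter $2\lambda+jh$ centralizes the triple, so it is orthogonal to $h$, and $(\lambda,h)<0$. This contradicts the minimality of $\lambda$. So \eqref{eq:diff} is surjective.

Put $\sigma=\mu-\delta$. By \eqref{eq:mu}, $\ad\sigma$ maps $\fg^{(1)}_{\ge2-\eta}$ into $\fg^{(1)}_{\ge2}$. Hence
\[
t[\sigma,b_t]+[a_t,b_t]+\tfrac12[y_t,y_t]=0,\qquad(a_t,y_t,b_t)\in Y[[t]],
\]
is an equation in $\fg^{(1)}_{\ge2}[[t]]$. By Hensel's lemma it has a solution with constant term $(a,y,b)$. This is the hypothesis of Lemma \ref{lem:model}(3) for $\xi=\psi\otimes\sigma$. By Claim 1, $\mu$ acts on all of $\fg^{(1)}$ with weight $1$. But by \eqref{eq:mu}, $\mu$ has positive weights on $\fz\cap\fg_{\ge1}$. So $\fz\cap\fg_{\ge1}$ kills $\fg^{(1)}$, and $y$ does not contribute to $\bar x$.
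\end{proof}

Now suppose that $\fg^{(1)}\neq0$, and fix $\rho_x\in\Omega$ with $x\in H^1(\Gamma,\fu)$. Put $\fz^+=\fz\cap\fu$, so that $\fa\oplus\fz^+$ is a Borel subalgebra of $\fz$. Consider the classes
\[
x'=\ur\otimes a_0+\log\epsilon\otimes a_1,\qquad a_0\in\fa\oplus\fz^+,\quad a_1\in E\delta\oplus\fz^+.
\]
They satisfy $[x',x']=0$ because $H^2(\Gamma,E)=0$. The element $[x',x]\in\fg^{(1)}$ is a linear function of $\bar x'$. Since $\bar\fz$ is a quotient of $\fz$ in which $\delta$ is nonzero, the elements $\bar x'$ form a space of dimension $\dim\bar\fz+1$. By \eqref{eq:vinberg}, there is an $x'$ with $\bar x'\ne0$ and $[x',x]=0$. Scale it so that the coefficient of $\delta$ in $a_1$ is $0$ or $1$.

We have $[x+tx',x+tx']=0$. By Claim 1, the $\fa$-components of $a_0$ and $a_1$ kill $\fg^{(1)}$. We may therefore discard them without changing $\bar x'$, and then $x'\in H^1(\Gamma,\fu)$. For small $t\ne0$, both $\rho_x$ and $\rho_{x+tx'}$ lie in $\Omega$. Claim 2 gives $\bar x=\bar x+t\bar x'=0$, a contradiction. \qed

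\section{Hodge--Tate regular crystalline lifts}

\begin{thm}\label{thm:approx}
Let $G$ and $p$ be arbitrary, and let $\rho:\Gamma\to G(E)$ be triangular. There is a finite unramified extension $E'/E$ such that $\rho$ is a limit of Hodge--Tate regular representations $\Gamma\to G(E')$ which become crystalline over a finite tame extension of $K$. If the prime-to-$p$ part of $e_K$ divides $e_E$, they can be chosen crystalline.
\end{thm}

\subsection{Lubin--Tate characters}\label{ss:LT}
Let $K'/K$ be unramified of degree $f$, where $w^f=1$, and let $k'$ be its residue field. Replace $E$ by a finite unramified extension whose residue field, which we again call $k$, contains a copy of $k'$. Let $r:I\to\cO_{K'}^\times$ be the restriction to inertia of a Lubin--Tate character of $K'$.

Let $\cX$ be the group of continuous homomorphisms $v:\cO_{K'}^\times\to T(\cO_E)$. The group $C=\Gal(K'/K)$ acts on it by $(Fv)(x)=w(v(F^{-1}x))$. Fix a twist $s=s_0\nu(\chi)\theta$. As in \cite[Lemma 4]{L20}, each $v\in\cX^C$ defines a representation
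\[
s_v:\Gamma\to N_L(T)(\cO_E),\qquad s_v|_I=v\circ r,\quad s_v(F)=s(F).
\]
The representation $s$ itself corresponds to $v=[\bar v]\cdot\nu(\chi)$. Here $[\bar v]$ is the Teichm\"uller lift of the character $\bar v$ which describes $\bar s|_I$.

Let $\cX^{\alg}\subset\cX$ consist of the characters
\[
x\mapsto\prod_{\sigma:K'\to\bQp}m_\sigma(\sigma x),\qquad m_\sigma\in X_*(T),
\]
where $m_\sigma$ depends only on the $G_E$-orbit of $\sigma$. If $v\in(\cX^{\alg})^C$, then $s_v$ is crystalline, and the labeled Hodge--Tate cocharacters of $s_v|_{G_{K'}}$ are the $m_\sigma$; see \cite[Appendix A]{L20}.

\begin{lem}\label{lem:tame-approx}
If the prime-to-$p$ part of $e_K$ divides $e_E$, then $[\bar v]$ is a limit of elements of $(\cX^{\alg})^C$.
\end{lem}

\begin{proof}
We first show that $\cX^{\alg}$ surjects onto $\bar\cX=\Hom(k'^\times,T(k))$. The embeddings in one $G_E$-orbit all have the same reduction, which generates the cyclic group $\Hom(k'^\times,k^\times)$. So it suffices to find, for each prime $\ell\ne p$, an orbit of size prime to $\ell$.

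The orbits of $G_E$ are the orbits of its inertia group $I_E$. A Sylow pro-$\ell$ subgroup of the inertia group of $\Qp$ is isomorphic to $\bZ_\ell$. Those of $I_E$ and $I$ are conjugate to its subgroups $e_E\bZ_\ell$ and $e_K\bZ_\ell$. By hypothesis, a Sylow pro-$\ell$ subgroup of $I_E$ therefore fixes some embedding of $K'$. The orbit of this embedding has size prime to $\ell$.

Next we follow \cite[Proposition 2]{L20}. Let $q$ be the order of the residue field of $K$. The $C$-module $\Hom(k'^\times,k^\times)\cong\bZ[C]/(F^{-1}-q)$ has a free resolution of length one. Hence its tensor product $\bar\cX$ with $X_*(T)$ is cohomologically trivial, and the invariant element $\bar v$ is a norm. So $\bar v$ lifts to some $v_1\in(\cX^{\alg})^C$. The powers $v_1^{|k|^n}$ converge to $[\bar v]$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Theorem \ref{thm:unobstructed}, we may assume that $\rho$ takes values in $P=LU$, has Levi part $s=s_0\nu(\chi)\theta$, and satisfies $H^2(\Gamma,\fu)=0$. Then $X_P\to X_L$ is smooth at $\rho$, so it has a local section through $\rho$. Thus every $s_v$ close enough to $s$ is the Levi part of a representation $\rho_v:\Gamma\to P(E)$ close to $\rho$.

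Assume first that the prime-to-$p$ part of $e_K$ divides $e_E$. The character $\nu(\chi)$ is a limit of characters $\nu_n(\epsilon)$ with $\nu_n\in(p-1)X_*(A)$, and these lie in $(\cX^{\alg})^C$. Together with Lemma \ref{lem:tame-approx}, this gives $v'\in(\cX^{\alg})^C$ as close as we like to $[\bar v]\nu(\chi)$.

The group $C$ permutes the $G_E$-orbits of embeddings freely, since it acts freely on the embeddings of $k'$. So there is $v''\in(\cX^{\alg})^C$ all of whose cocharacters $m_\sigma$ are regular. Choose $\lambda\in X_*(A)$ with $P=P(\lambda)$, and put
\[
v=v'\cdot(v'')^{N}\cdot\lambda(\epsilon)^{N'},\qquad N'\gg N\gg0.
\]
We take $N$ and $N'$ divisible by $|k|-1$ and by a large power of $p$. Then $s_v$ is close to $s$, and it is crystalline and Hodge--Tate regular.

Let $D$ be a faithful representation of $G$. The subspaces $D_{\lambda\ge i}$ are stable under $\rho_v$. The graded piece $D_{\lambda=i}$ is crystalline, and its Hodge--Tate weights differ from $iN'$ by amounts bounded independently of $N'$. Now let $M$ be any crystalline representation with all weights at least $2$. Then $H^2(\Gamma,M)=0$, and the dimension formula \cite[3.8.4]{BK90} gives $H^1_f(\Gamma,M)=H^1(\Gamma,M)$. Applying this to $M=\Hom(D_{\lambda=i},D_{\lambda>i})$, we see by descending induction on $i$ that each $D_{\lambda\ge i}$ is crystalline. So $\rho_v$ is crystalline. Its Hodge--Tate cocharacters are conjugate to those of $s_v$, hence regular.

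For general $E$, take $v'=[\bar v]\nu_n(\epsilon)$ instead. The same argument applies after restriction to a finite tame extension of $K$ on whose inertia group $\bar s$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:triangular} gives a triangular lift of $\bar\rho$ over $W(k)$. After a finite unramified extension, $E$ contains $W(k)$. The lifts of $\bar\rho$ to $G(\cO_{E'})$ form an open subset of $\Hom(\Gamma,G(E'))$, so Theorem \ref{thm:approx} finishes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The condition on ramification}
Suppose that some prime $\ell\neq p$ divides $e_K$ to a higher power than it divides $e_E$. Replace $K$ by an unramified extension containing the $\ell$-th roots of unity; this does not change $e_K$.

On inertia, a crystalline character $G_K\to\cO_{E^{\ur}}^\times$ is given by $\prod_\sigma\sigma^{n_\sigma}$, with $n_\sigma$ constant on the $I_E$-orbits of embeddings of $K$. The orbit of $\sigma$ has size $e_{\sigma(K)E}/e_E$, which is divisible by $\ell$. So on inertia the reduction is a power, with exponent divisible by $\ell$, of the mod $p$ Lubin--Tate character of $K$. Hence the latter character has no crystalline lift over $E^{\ur}$.

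\subsection{The unramified extension}
Let $p$ be odd and $K=\Qp$. Let $\bar\rho:\Gamma\to\PGL_2(\bF_p)$ be the tame representation which sends a generator of tame inertia to $\operatorname{diag}(1,-1)$ and $F$ to $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We show that it has no crystalline lift $\rho$ to $\PGL_2(\Zp)$.

By results of Wintenberger, Conrad and Patrikis (see \cite[\S3.2]{Pa19}), such a $\rho$ would lift to a crystalline representation $\tilde\rho:\Gamma\to\GL_2(\bQp)$. Each Galois conjugate of $\tilde\rho$ is a twist of $\tilde\rho$ by a crystalline character. Comparing determinants, which are powers of $\epsilon$ on $I$, shows that this character is unramified. So $\tilde\rho(I)\subset\GL_2(\Zp)$. The reduction of $\tilde\rho|_I$ is then a sum of two distinct characters $I\to\bF_p^\times$ which are exchanged by $F$. This is impossible, because $F$ fixes every such character.

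\subsection{The group $\SL_2$ at $p=2$}
Let $K/\bQ_2$ be a finite extension not containing $\sqrt{-1}$, for example an unramified one. For $\theta\in H^1(\Gamma,\bF_2)$ we have $\theta\cup\theta=\theta\cup(-1)$, so we can choose $\theta$ with $\theta\cup\theta\ne0$. Let $\rho_0:\Gamma\to\GL_2(\bZ_2)$ be the permutation representation on $\Gamma/\ker\theta$. Its reduction $\bar\rho$ takes values in $\SL_2(\bF_2)$, and $\det\rho_0\equiv1+2\theta$ modulo $4$.

A lift of $\bar\rho$ to $\SL_2(W_2(\bar{\bF}_2))$ would have the form $(1+2z)\rho_0$, with $z\in Z^1(\Gamma,\mathfrak{gl}_2)$ and $\operatorname{tr}z=\theta$. The module $\mathfrak{gl}_2$ is induced from $\ker\theta$. So the class of $z$ is a corestriction from $\ker\theta$, and $\theta\cup z=0$. Taking traces gives $\theta\cup\theta=0$, a contradiction.

Thus, for $\SL_2$ and unramified $K/\bQ_2$, both conclusions of Lin's theorem can fail when $\bar\rho$ is not completely reducible.

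\begin{thebibliography}{BMR05}
\bibitem[Ar68]{Ar68} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem[BMR05]{BMR05} M. Bate, B. Martin, G. R\"ohrle, \emph{A geometric approach to complete reducibility}, Invent. Math. 161 (2005).
\bibitem[BK90]{BK90} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[Bo03]{Bo03} G. B\"ockle, \emph{Lifting mod $p$ representations to characteristics $p^2$}, J. Number Theory 101 (2003).
\bibitem[CDF24]{CDF24} A. Conti, C. Demarche, M. Florence, \emph{Lifting Galois representations via Kummer flags}, arXiv:2403.08888.
\bibitem[EG23]{EG23} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.
\bibitem[GM88]{GM88} W. Goldman, J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
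\bibitem[HM03]{HM03} R. Hain, M. Matsumoto, \emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$}, Compositio Math. 139 (2003).
\bibitem[He13]{He13} S. Herpel, \emph{On the smoothness of centralizers in reductive groups}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[Ja04]{Ja04} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie Theory, Progr. Math. 228, 2004.
\bibitem[Ke78]{Ke78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[Ki09]{Ki09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[L20]{L20} Z. Lin, \emph{Crystalline lifts and a variant of the Steinberg--Winter theorem}, arXiv:2011.08766.
\bibitem[L20b]{L20b} Z. Lin, \emph{Lyndon--Demushkin method and crystalline lifts of $G_2$-valued Galois representations}, arXiv:2011.08773.
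\bibitem[L23]{L23} Z. Lin, \emph{Heisenberg varieties and the existence of de Rham lifts}, arXiv:2309.00761.
\bibitem[L26]{L26} Z. Lin, \emph{Algorithmic universal \'etale $(\varphi,\Gamma)$-modules}, arXiv:2608.01567.
\bibitem[Lu26]{Lu26} Y. Luo, \emph{Lifting mod $p$ Galois representations over local fields}, arXiv:2610.38581.
\bibitem[PQ24]{PQ24} V. Pa\v sk\=unas, J. Quast, \emph{On local Galois deformation rings: generalised reductive groups}, arXiv:2404.14622.
\bibitem[Pa19]{Pa19} S. Patrikis, \emph{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019).
\bibitem[Se97]{Se97} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem[Vi76]{Vi76} \`E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR Izv. 10 (1976).
\end{thebibliography}

\end{document}
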